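\documentclass[final,3p,times]{elsarticle}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newproof{pf}{Proof}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pro}{\mathrm{Pro}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\begin{frontmatter}

\title{Linear Bandits and the Computational Price of Avoiding False Confidence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A linear bandit is a sequential decision problem in which the expected reward is an unknown linear function of a $d$-dimensional action. Over $T$ rounds, a learner that acts on confidence ellipsoids has regret of order $d\sqrt T$, up to logarithms, but it must solve an intractable problem in each round. Thompson sampling needs only linear optimization, and it has a weaker guarantee. Agrawal and Goyal asked whether efficient learners can reach the statistical optimum. We show that they cannot, unless $\mathrm{NP}\subseteq\mathrm{P/poly}$. For every $\epsilon>0$, every polynomial-time learner has worst-case regret at least $d^{9/8-\epsilon}\sqrt T$ in infinitely many dimensions. The action sets are chosen adaptively, as in the original question. They are described to the learner in full, and linear functions can be maximized over them exactly in polynomial time.

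The proof is a computational version of the false confidence theorem of Balch, Martin and Ferson. Their small set around the true parameter is replaced by a set that no efficient procedure can hit. We show that an adversary can keep the truth in such a set while the data accumulate. No cryptographic or average-case assumption is needed.
\end{abstract}

\begin{keyword}
linear bandits\sep false confidence\sep computational--statistical gap\sep Thompson sampling\sep list decoding
\end{keyword}
\end{frontmatter}

\section{Introduction}

In a linear bandit, a learner is repeatedly offered a set of actions, picks one, and sees a noisy reward. The model is used for recommendation, routing and allocation, where the actions are often too numerous to list. What the learner usually does have is an algorithm that would find the best action if the reward function were known. The basic computational question is whether that algorithm is enough to learn at the best possible rate.

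\subsection{A Persistent Gap}

The optimal regret is of order $d\sqrt T$, up to logarithms \cite{dani,oful}. For general action sets that change over time, the algorithms known to attain it are inefficient. The published efficient guarantees are of order $d^{3/2}\sqrt T$ \cite{dani,ag,al,zhu}. Agrawal and Goyal \cite[Secs.~1 and 2.4]{ag} posed two forms of the resulting problem: to find an efficient algorithm with the optimal regret, and to determine whether computational and statistical limits differ.

The partial answers so far concern particular algorithms or particular sets. Dani, Hayes and Kakade \cite{dani} observed that the optimization step of the ellipsoid-based algorithm is NP-hard. Hamidi and Bayati \cite{hb} showed that linear Thompson sampling can fail unless its variance is inflated. Neither result excludes a different algorithm. The optimal rate is efficiently attainable on ellipsoids \cite{zhc} and on smooth, strongly convex sets \cite{ajp}. Recent work gives a new efficient randomized method \cite{kls} and determines the statistical rate for adaptive menus of a given size \cite{jin}. We know of no published lower bound above $d\sqrt T$, by a power of $d$, that applies to all polynomial-time learners.

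\subsection{An Older Argument}

The two leading algorithms represent uncertainty in different ways. Optimism uses a confidence region. Thompson sampling \cite{thompson} uses a probability distribution over the parameter. Balch, Martin and Ferson \cite{bmf} proved that distributions with bounded densities are exposed to \emph{false confidence}. A sufficiently small set around the true parameter receives little probability, and so its complement, which is false, is strongly believed. They also showed that confidence regions meet the validity criterion of Martin and Liu \cite{ml}, which rules this out.

For a statistician, that is a reason to use confidence regions. For a learner with limited time, it raises a further question. The protection is of no use unless one can compute which propositions the region supports.

\subsection{Definitions}

The \emph{parameter} is a fixed $\theta\in\R^d$ with Euclidean norm $|\theta|\le1$. In round $t$, an \emph{adversary} chooses a finite subset $A_t$ of the unit ball. The choice may depend on $\theta$ and on everything that has happened so far, and the adversary has no time limit. The learner picks $a_t\in A_t$ and receives $y_t=\ip{a_t}{\theta}+\varepsilon_t$, where the $\varepsilon_t$ are independent standard normal variables. The \emph{regret} is
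\[
\Reg_T=\sum_{t=1}^T\Big(\max_{a\in A_t}\ip a\theta-\ip{a_t}{\theta}\Big).
\]

A family of action sets, each with a finite description, is \emph{tractable} if one polynomial-time algorithm takes a description and a rational vector $x$ and returns an exact maximizer of $\ip ax$ over the set.

An \emph{efficient learner} is a randomized algorithm that receives $d$, $T$, the descriptions of $A_1,\dots,A_t$, and the past rewards. Rewards are clipped to $[-2^p,2^p]$ and rounded down to multiples of $2^{-p}$, where $p$ is any polynomial in $d$ and $T$ that the learner likes. It returns an element of $A_t$ in time polynomial in $d$, $T$ and the length of its input. It may be tailored to the family and may do anything with the descriptions. In particular, it is not confined to calling an optimization oracle.

For matrices, $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_*$ are the operator, Frobenius and nuclear norms.

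\subsection{Our Contribution}

We answer the question of Agrawal and Goyal under the worst-case assumption $\mathrm{NP}\not\subseteq\mathrm{P/poly}$. There is a tractable family on which efficient learners lose a factor of nearly $d^{1/8}$. Some assumption is needed, since the gap on this family disappears if $\mathrm P=\mathrm{NP}$.

In Section~\ref{sect:hidden}, we build the family. Each set contains many short actions and some long ones, and each long action encodes a satisfying assignment of a Boolean formula. Linear optimization is easy, yet weak measurements of a long action reveal almost nothing about the assignment.

In Section~\ref{sect:fc}, we prove a false confidence theorem for efficient learners. An adversary can keep a long action profitable throughout the game while the learner continues to play short ones.

In Section~\ref{sect:price}, we deduce the regret bound and compare it with what confidence regions achieve.

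Several ingredients are borrowed. Hiding a long vector in a ball is the classical obstacle to computing volumes and radii from an oracle \cite{bf,brieden}. Aligning an action with the estimation error appears in \cite{hb}. List-decodable encodings of NP witnesses go back to \cite{ks}, and randomized encoding against a noisy observer goes back to \cite{wyner}. Codes were used to prove computational--statistical gaps for supervised learning in \cite{dgr,bkst}. A gap based on NP-hardness is known for reinforcement learning \cite{kllm}, where the difficulty lies in the transition dynamics. A bandit has no such dynamics.

\section{Hidden Actions}
\label{sect:hidden}

We need action sets with two properties that pull in opposite directions. A long action must be easy to find for anyone who knows its direction approximately, or the family would not be tractable. It must also stay hidden from someone who knows its direction only slightly less well.

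Section~\ref{subsect:sets} defines the sets. Section~\ref{subsect:opt} proves the first property, and Section~\ref{subsect:dilution} proves the second.

\subsection{Construction of the Action Sets}
\label{subsect:sets}

Let $k\le m$ be positive integers, where $m\ge64$ is a power of $4$. Let $q$ be the power of $4$ with $km\le q<4km$, and put $d=qm$. We divide $x\in\R^d$ into blocks $x_i\in\R^m$, indexed by $i\in\F_q$.

A \emph{pad} is a sign vector $z=\big((-1)^{\mathrm{Tr}\,P(\alpha)}\big)_{\alpha\in\F_m}$, where $P\in\F_m[X]$ has degree less than $12$ and $\mathrm{Tr}$ is the trace to $\F_2$. A random pad is obtained from a uniform $P$. Its coordinates are unbiased and $12$-wise independent. Given \emph{masks} $\xi_s\in\{\pm1\}^m$, one for each $s\in\F_q$, define unit vectors
\[
c(s,z)=m^{-1/2}\,\xi_s\circ z,
\]
where $\circ$ is the coordinatewise product. Let $B$ be the least positive integer with $B^2\ge8\log(243\,qm^{12})$. We use masks with the following property: for all $x\in\R^m$, all distinct $s_1,\dots,s_m$, and all pads $z_1,\dots,z_m$,
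\begin{equation}
\label{eq:masks}
\sum_{l=1}^m\ip{x}{c(s_l,z_l)}^2\le B^2|x|^2 .
\end{equation}

Such masks exist. Choose them uniformly and independently, and fix the $s_l$ and $z_l$. The matrix $C$ with columns $c(s_l,z_l)$ then has independent entries $\pm m^{-1/2}$. For unit vectors $x$ and $x'$, Hoeffding's inequality gives $\Pro(|x^\top Cx'|>B/2)\le2e^{-mB^2/8}$. The norm $\|C\|$ is at most twice the maximum of $|x^\top Cx'|$ over a $1/4$-net of the sphere, and there is such a net with at most $9^m$ points. Hence \eqref{eq:masks} fails with probability at most $2(81qm^{12})^me^{-mB^2/8}\le2\cdot3^{-m}<1$.

For $w\in\{0,1\}^k$, let $f_w(X)=\sum_{l=1}^kw_lX^{l-1}\in\F_q[X]$. A \emph{codeword for $w$} is a unit vector
\[
u=q^{-1/2}\big(c(f_w(i),z_i)\big)_{i\in\F_q},
\]
with any pads $z_i$. A \emph{random codeword for $w$} uses independent random pads.

Let $r$ be the least integer power of $2$ with
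\[
r\ge3B\sqrt{3(1+\log_4d)/m}.
\]
Then $m^{-1/2}\le r=O(m^{-1/2}\log d)$, and we take $m$ large enough that $r<1$. A \emph{base vector} has exactly $4^l$ nonzero coordinates, each equal to $\pm r2^{-l}$, for some $0\le l\le\log_4d$. Every base vector has norm $r$.

A \emph{formula} is a $k$-bit string $\varphi$ that encodes a Boolean formula in the variables $w_1,\dots,w_k$. Define
\[
K_\varphi=\{\text{base vectors}\}\cup\{\text{codewords for assignments that satisfy }\varphi\}.
\]
Our family $\mathcal A$ consists of the sets $LK_\varphi$, where $L$ is an invertible rational matrix with $\|L\|\le1$. A description lists $k$, $m$, the two fields, the masks, $\varphi$ and $L$.

\subsection{Computation of the Best Action}
\label{subsect:opt}

We use the weighted list decoder of Guruswami and Sudan \cite{gs}; see also \cite{kv}. Given nonnegative integers $v_{i,s}$ for $i,s\in\F_q$, it lists every polynomial $f$ of degree at most $k$ for which
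\begin{equation}
\label{eq:gs}
\sum_iv_{i,f(i)}>\Big(k\sum_{i,s}v_{i,s}^2\Big)^{1/2}.
\end{equation}
Its running time is polynomial in $q$ and $\sum_{i,s}v_{i,s}$.

\begin{lem}
\label{lem:opt}
The family $\mathcal A$ is tractable. Moreover, from any codeword in $K_\varphi$, a satisfying assignment of $\varphi$ can be computed in polynomial time.
\end{lem}

\begin{pf}
Replacing $x$ by $L^\top x$, it suffices to optimize over $K_\varphi$. We may assume $x\ne0$.

The best base vector is found by sorting the coordinates of $x$ by absolute value. Write its value as $r\eta$. The $4^l$ largest absolute values sum to at most $2^l\eta$, so each coordinate of rank at least $4^l$ has absolute value at most $2^{-l}\eta$. The coordinates with ranks in $[4^l,4^{l+1})$ therefore contribute at most $3\eta^2$ to $|x|^2$. Thus $|x|^2\le3(1+\log_4d)\eta^2$, and
\begin{equation}
\label{eq:base}
r\eta\ge3B|x|/\sqrt m .
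\end{equation}

Next, compute $h_{i,s}=\max_z\ip{x_i}{c(s,z)}$ by enumerating the $m^{12}$ pads. These numbers are nonnegative, because a random pad has mean zero. Let $S_i$ be a set of $m$ symbols $s$ with the largest values of $h_{i,s}$. By \eqref{eq:masks}, $\sum_{s\in S_i}h_{i,s}^2\le B^2|x_i|^2$. Consequently $h_{i,s}\le B|x_i|/\sqrt m$ for $s\notin S_i$.

Choose a rational $\delta$ between $|x|/(2\sqrt d)$ and $|x|/\sqrt d$. Set $v_{i,s}=\lfloor h_{i,s}/\delta\rfloor$ for $s\in S_i$, and $v_{i,s}=0$ otherwise. Then
\[
\sum_{i,s}v_{i,s}^2\le B^2|x|^2/\delta^2\le4B^2d,
\qquad
h_{i,s}\le\delta v_{i,s}+\delta+B|x_i|/\sqrt m .
\]
The decoder therefore runs in polynomial time. If $f_w$ fails \eqref{eq:gs}, then every codeword $u$ for $w$ satisfies
\[
\ip xu\le\frac1{\sqrt q}\sum_ih_{i,f_w(i)}
\le B\sqrt{\frac kq}\,|x|+\delta\sqrt q+\frac{B|x|}{\sqrt m}
\le\frac{3B|x|}{\sqrt m}.
\]
Here we used $\sum_i|x_i|\le\sqrt q\,|x|$ and $q\ge km$. By \eqref{eq:base}, such a codeword does not beat the best base vector.

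It remains to go through the list. Keep each polynomial that equals $f_w$ for a satisfying assignment $w$, and choose its best pads block by block. The best of these codewords and the best base vector is an exact maximizer.

Finally, if $x$ is a codeword for $w$, then $\ip xx=1>3B/\sqrt m$. So $f_w$ is on the list. \qed
\end{pf}

\subsection{Dilution of the Assignment}
\label{subsect:dilution}

The polynomial $f_w$ is determined by any $k$ of its $q$ values, so without pads, even a faint signal in every block would give $w$ away. The pads prevent this.

\begin{lem}
\label{lem:dilution}
Let $u$ be a random codeword for $w$, let $0\le\lambda\le1$, and suppose that $Z$ given $u$ has law $N(\lambda\sqrt q\,u,I_d)$.
\begin{enumerate}
\item[(a)] The laws of $Z$ for any two strings $w$ are within $2/m$ in total variation.
\item[(b)] $\E\big|\E[u\mid Z]\big|^2\le3/m$ and $\E\big\|\E[uu^\top\mid Z]-I/d\big\|_*\le3/\sqrt m$.
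\end{enumerate}
\end{lem}

\begin{pf}
The blocks are independent, so we first consider one block, with symbol $s$. Write $c=c(s,z)$, and let $\E_0$ be expectation over $y\sim N(0,I_m)$. The density of the observed block relative to $N(0,I_m)$ is
\[
\mathcal L_s(y)=\E_z\,\ell_c(y),\qquad\ell_c(y)=\exp\big(\lambda\ip cy-\lambda^2/2\big).
\]
Let $c'=c(s',z')$ use an independent pad, and put $\rho=\ip c{c'}$. Then $\E_0\ell_c\ell_{c'}=e^{\lambda^2\rho}$. For any $s$ and $s'$, equal or not, $\rho$ is an average of $m$ unbiased, $12$-wise independent signs. Its first twelve moments are thus those of an average of independent signs. In particular,
\[
\E\rho=\E\rho^3=0,\qquad\E\rho^2=1/m,\qquad\E\rho^4\le3/m^2,\qquad\E\rho^{12}\le10395/m^6 .
\]

For (a), expand $\E_0(\mathcal L_s-\mathcal L_{s'})^2$ in powers of $\lambda^2$. The terms of order at most $12$ cancel. Since $|\rho|\le1$, what remains is at most
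\[
4\cdot10395\,m^{-6}\sum_{j\ge13}1/j!\le m^{-6}.
\]
The total variation distance for one block is therefore at most $m^{-3}/2$. There are $q\le4m^2$ blocks.

For (b), take $s'=s$. Put $\bar c=\E[c\mid y]$ and $\Xi=\E[cc^\top\mid y]-I/m$. Since $\E_zc=0$, Jensen's inequality gives $\mathcal L_s\ge e^{-1/2}$. Hence
\[
\E|\bar c|^2=\E_0\frac{|\E_z\,c\,\ell_c|^2}{\mathcal L_s}
\le e^{1/2}\,\E\big[\rho\,e^{\lambda^2\rho}\big]\le\frac{e^{1/2}(e-1)}m\le\frac3m .
\]
Similarly,
\[
\big(\E\|\Xi\|_F\big)^2\le\E_0\big\|\E_z(cc^\top-I/m)\ell_c\big\|_F^2
=\E\big[(\rho^2-1/m)e^{\lambda^2\rho}\big]\le\frac{4(e-2)}{m^2}.
\]
In the last step, the terms of orders $0$ and $1$ vanish, and $|\E(\rho^2-1/m)\rho^j|\le4/m^2$ for $j\ge2$. It follows that $\E\|\Xi\|_*\le\sqrt m\,\E\|\Xi\|_F\le2/\sqrt m$.

The blocks remain independent given $Z$. With $\bar u=\E[u\mid Z]$, we have $|\bar u|^2=q^{-1}\sum_i|\bar c_i|^2$ and
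\[
\E[uu^\top\mid Z]-I/d=\bar u\bar u^\top+q^{-1}\,\mathrm{diag}\big(\Xi_i-\bar c_i\bar c_i^\top\big)_{i\in\F_q}.
\]
The expected nuclear norm is at most $6/m+2/\sqrt m\le3/\sqrt m$. \qed
\end{pf}

\section{A False Confidence Theorem for Efficient Learners}
\label{sect:fc}

So far we have shown only that one kind of weak measurement cannot uncover a codeword. A bandit learner chooses its own measurements and keeps taking them. The adversary has to control both what is measured and how long a hidden action stays in use.

Section~\ref{subsect:insight} explains the plan informally. Section~\ref{subsect:adversary} defines the adversary, Section~\ref{subsect:info} identifies what the learner can find out, and Section~\ref{subsect:theorem} proves the theorem.

\subsection{Motivating Insight}
\label{subsect:insight}

The proof in \cite{bmf} places the truth in a set that is too small to receive much belief. Consider, in that light, the parameter values at which a codeword is the best action. By Lemma~\ref{lem:opt}, anyone who can sample from this set can satisfy $\varphi$. If $\varphi$ is hard, then every efficiently samplable belief must put most of its mass on the complementary proposition, ``a base action is best.'' Limited running time now does the work that a bounded density did before.

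To make that proposition false, the adversary rotates $K_\varphi$ so that a codeword has correlation about $\kappa$ with the current estimation error. The codeword then earns about $\kappa|\theta|$, while a base action earns at most $r|\theta|$.

Two things could spoil this. First, the learner could concentrate its measurements on a few blocks and decode them. The adversary prevents this by shrinking the action set in the directions already measured. Second, even evenly spread measurements eventually expose the codeword. The adversary therefore works in phases, with a new formula in each. An exposed codeword discloses a fraction $\kappa^2$ of the uncertainty about $\theta$, which allows about $\kappa^{-2}$ phases. Each phase then supplies a signal-to-noise ratio of about $\kappa^4m$ per block. Lemma~\ref{lem:dilution} tolerates a ratio of one, so we can take $\kappa=m^{-1/4}$, which is far larger than $r$.

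\subsection{Definition of the Adversary}
\label{subsect:adversary}

Fix integers $N\ge3$ and $\gamma\ge1$. For large $k$, let $m$ be the least power of $4$ with $m\ge k^\gamma$, and define $q$, $d$, $r$ and the masks as above. Put
\[
T=d^N,\qquad J=\sqrt m,\qquad\kappa=m^{-1/4},\qquad\kappa'=\sqrt{1-\kappa^2},\qquad
H=\big\lceil2r^2T/d^2\big\rceil,\qquad\Lambda=Hd/J .
\]
The number $\Lambda$ is an integer greater than one. Since $r^2\ge1/m$ and $T\ge d^3$,
\begin{equation}
\label{eq:H}
2r^2T/d^2\le H\le4r^2T/d^2 .
\end{equation}
For the analysis, draw $\theta\sim N(0,I/(4dH))$. We return to a fixed parameter in Section~\ref{sect:price}.

Let $\mathcal D$ be a distribution on satisfiable formulas, to be chosen later. The game has $J$ phases of $T/J$ rounds. The adversary keeps a vector $\mu$ and a number $\tau>0$, starting from $\mu=0$ and $\tau^2=1/(4dH)$. Each phase proceeds as follows.
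\begin{enumerate}
\item Draw $\varphi\sim\mathcal D$. Let $w$ be its lexicographically first satisfying assignment, and let $u$ be a random codeword for $w$.
\item Draw $g\sim N(0,I)$ and put $U=\kappa(\theta-\mu)/\tau+\kappa'g$. Draw $Q$ uniformly from the orthogonal matrices with $Qu=U/|U|$. Obtain $\tilde Q$ by rounding the entries of $(1-1/(2d))Q$ to multiples of $1/(2d^2)$. Then $\|\tilde Q\|\le1$ and $\|\tilde Q-Q\|\le1/d$.
\item In round $t$, offer $A_t=\tilde QM_tK_\varphi$, where $M_t=I$ in the first round of the phase. If the learner plays $a_t=\tilde QM_tb_t$ with $b_t\in K_\varphi$, set
\[
M_{t+1}=M_t\big(I-b_tb_t^\top/\Lambda\big).
\]
\item At the end of the phase, let $W=\sum_ta_ta_t^\top$, with the sum over the phase. Draw $\zeta\sim N\big((\Lambda I-W)\theta,\,\Lambda I-W\big)$ and put $Y=\big(\sum_ta_ty_t+\zeta\big)/\Lambda$. The next values of $\tau$ and $\mu$ are given by
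\[
\tau_+^{-2}=(\kappa'\tau)^{-2}+\Lambda,\qquad
\mu_+=\tau_+^2\big((\kappa'\tau)^{-2}(\mu+\tau\kappa U)+\Lambda Y\big).
\]
\end{enumerate}

The update in step 3 is the matrix recursion used for online debiasing in \cite{dmst}. Here it limits the learner's information. Since $|b_t|^2\le1<\Lambda$, each $M_t$ is invertible, $\|M_t\|\le1$, and
\[
M_{t+1}M_{t+1}^\top\preceq M_tM_t^\top-(M_tb_t)(M_tb_t)^\top/\Lambda .
\]
Summing gives $W\preceq\Lambda I$, so step 4 is well defined. Also $\tr M_{t+1}\ge\tr M_t-|b_t|^2/\Lambda$. If only base vectors have been played in the phase, then \eqref{eq:H} gives
\begin{equation}
\label{eq:trace}
\frac{\tr M_t}{d}\ge1-\frac{Tr^2}{J\Lambda d}=1-\frac{Tr^2}{Hd^2}\ge\frac12 .
\end{equation}
Each $M_t$ is a product of at most $T$ rational matrices whose entries have $O(\log d)$ bits and a common denominator. All descriptions therefore have length polynomial in $k$, with a bound that does not depend on $\mathcal D$.

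\subsection{The Learner's Information}
\label{subsect:info}

Call the rewards of a phase, together with $\zeta$, its \emph{record}. The \emph{past} $\mathcal P$ of a phase consists of all the learner's random bits and, for each earlier phase, $\varphi$, the pads, $U$, $Q$ and the record. It determines $\mu$, $\tau$ and the learner's state.

\begin{lem}
\label{lem:info}
In every phase, the following hold.
\begin{enumerate}
\item[(a)] Given $\theta$, $\mathcal P$ and the choices in steps 1 and 2, we have $Y\sim N(\theta,I/\Lambda)$. The conditional law of the record, given these variables and $Y$, depends only on $(\mathcal P,\varphi,Q,Y)$.
\item[(b)] Given $\mathcal P$, we have $\theta\sim N(\mu,\tau^2I)$. Moreover, $1/(20dH)\le\tau^2\le1/(4dH)$.
\item[(c)] Given $\mathcal P$, we can write
\begin{equation}
\label{eq:rep}
\theta=\mu+\tau\kappa|U|\,Qu+\tau\kappa'g',
\end{equation}
where $(\varphi,u)$, $|U|$, $Q$ and $g'$ are independent, $Q$ is Haar distributed, and $U$ and $g'$ are standard normal.
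\end{enumerate}
\end{lem}

\begin{pf}
Fix $(\mathcal P,\varphi,Q)$, so that each action is a function of the preceding rewards. The density of the record under $\theta$, relative to its law under $\theta=0$, is
\[
\exp\Big(\sum_t\big(y_t\ip{a_t}\theta-\tfrac12\ip{a_t}\theta^2\big)+\ip\zeta\theta-\tfrac12\theta^\top(\Lambda I-W)\theta\Big)
=\exp\Big(\Lambda\ip Y\theta-\tfrac12\Lambda|\theta|^2\Big).
\]
Thus $Y$ is sufficient. The density integrates to one for every $\theta$, which identifies the moment generating function of $Y$ under $\theta=0$ as that of $N(0,I/\Lambda)$. Tilting by the density proves (a).

Suppose that $\theta\sim N(\mu,\tau^2I)$ given $\mathcal P$, as is true in the first phase. Put $g'=\kappa'(\theta-\mu)/\tau-\kappa g$. Then $U$ and $g'$ are independent standard normal vectors, independent of $(\varphi,u)$, and $\theta=\mu+\tau\kappa U+\tau\kappa'g'$. The direction $U/|U|$ is uniform and independent of $|U|$. So $Q$ is Haar distributed given $(\varphi,u,|U|,g')$, which proves (c) for this phase.

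Given $\mathcal P$ and $U$, the law of $\theta$ is $N(\mu+\tau\kappa U,(\kappa'\tau)^2I)$, and $\varphi$, the pads and $Q$ add no information. By (a), observing the record is equivalent to observing $Y$. The normal updating formula then gives the law $N(\mu_+,\tau_+^2I)$, which completes the induction. Finally, $\tau^{-2}$ increases from $4dH$ and never exceeds $(1-1/J)^{-J}(4dH+J\Lambda)\le20dH$. \qed
\end{pf}

Put $\sigma^2=(\kappa'\tau)^2+1/\Lambda$ and $Z=Q^\top(Y-\mu)/\sigma$. By Lemma~\ref{lem:info}, given $(\mathcal P,\varphi,Q,|U|)$ and $u$,
\begin{equation}
\label{eq:Z}
Z\sim N\big(\lambda\sqrt q\,u,\,I\big),\qquad
\lambda^2=\frac{\tau^2\kappa^2|U|^2}{\sigma^2q}\le\frac{\tau^2\kappa^2\Lambda|U|^2}{q}\le\frac{|U|^2}{4d}.
\end{equation}
On the event $|U|\le2\sqrt d$, whatever the learner chooses to measure, it learns no more about $u$ than the observer in Lemma~\ref{lem:dilution}.

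\subsection{Theorem}
\label{subsect:theorem}

The adversary does not have to generate hard formulas efficiently. A worst-case assumption is therefore enough, by a standard minimax argument; compare \cite{ly}.

\begin{lem}
\label{lem:hard}
Suppose $\mathrm{NP}\not\subseteq\mathrm{P/poly}$, and let $S$ be a polynomial. For infinitely many $k$, there is a distribution $\mathcal D$ on satisfiable formulas under which every circuit of size $S(k)$ finds a satisfying assignment with probability at most $1/10$.
\end{lem}

\begin{pf}
Suppose this fails for all large $k$. By the minimax theorem, some distribution on circuits of size $S(k)$ succeeds with probability at least $1/10$ on each satisfiable formula. A sample of $10k$ such circuits fails on a given satisfiable formula with probability at most $0.9^{10k}<2^{-k}$. There are at most $2^k$ formulas, so one sample succeeds on all the satisfiable ones. Checking its outputs decides satisfiability with a circuit of polynomial size. \qed
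\end{pf}

For a given phase, let $E$ be the event that every $b_t$ in the phase is a base vector and that $\sqrt d/2\le|U|\le2\sqrt d$. On $E$, the learner earns at most $r|\theta|$ per round in expected reward. The theorem says that $E$ is likely, and that on $E$ the hidden action $\tilde QM_tu\in A_t$ is better by a definite average margin.

\begin{thm}
\label{thm:fc}
Suppose $\mathrm{NP}\not\subseteq\mathrm{P/poly}$. Fix an efficient learner and integers $N\ge3$ and $\gamma\ge1$. For infinitely many $k$, there is a distribution $\mathcal D$ such that, in every phase and for every round $t$ of that phase,
\[
\Pro(E)\ge\frac45
\qquad\text{and}\qquad
\E\Big[1_E\big(\ip{\tilde QM_tu}\theta-r|\theta|\big)\Big]\ge\frac{\kappa}{50\sqrt H}.
\]
\end{thm}

\begin{pf}
All $o(1)$ terms refer to $k\to\infty$ and are uniform in $\mathcal D$ and in the phase.

\emph{Removing the assignment.} Consider a decoy version of the phase. It has the same past and the same $\varphi\sim\mathcal D$, but $u$ is a random codeword for the all-zero string. The action sets are still built from $K_\varphi$. The representations \eqref{eq:rep} and \eqref{eq:Z} hold in both versions. By Lemma~\ref{lem:dilution}(a), the two laws of $(\mathcal P,\varphi,Q,|U|,Y)$ differ in total variation by at most
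\[
2/m+\Pro\big(|U|>2\sqrt d\big)=o(1).
\]
By Lemma~\ref{lem:info}(a), the record is generated from these variables in the same way in both versions. So the probability that the learner plays a codeword changes by $o(1)$.

\emph{Constructing a circuit.} In the decoy version, $\varphi$ is independent of $\mathcal P$, $Q$, $\theta$ and the noise variables of the phase. Simulate the phase with the coordinates of $\theta$ and the noise variables truncated to $p'$ bits on each side of the binary point. Provided that none of them overflows, the simulated reward is within $\eta=(\sqrt d+1)2^{-p'}$ of the true one for as long as the actions agree. The learner sees a difference only if $y_t$ is within $\eta$ of a multiple of $2^{-p}$. Given the preceding rounds and $\theta$, this has probability at most $2\eta(2^p+1)$, because $\varepsilon_t$ has a unimodal density bounded by one. For a suitable polynomial $p'$, the simulation is therefore faithful with probability $1-o(1)$.

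In each simulated round, recover $b_t=(\tilde QM_t)^{-1}a_t$. If it is a codeword, use Lemma~\ref{lem:opt} to output a satisfying assignment. Apart from $\varphi$, the simulation needs only the learner's random bits and earlier inputs, $\tilde Q$, and the truncated numbers. These data are independent of $\varphi$ and have polynomial length, so we may fix them at values that maximize the probability of success. The result is a circuit with input $\varphi$. Its size is bounded by a polynomial $S(k)$ that depends on the learner, $N$ and $\gamma$, but not on $\mathcal D$ or on the phase.

Choose $k$ and $\mathcal D$ from Lemma~\ref{lem:hard} for this $S$. The learner then plays a codeword in the real phase with probability at most $1/10+o(1)$. Since $|U|/\sqrt d\to1$ in probability, $\Pro(E)\ge4/5$ for large $k$.

\emph{Bounding the margin.} Let $\mathcal G$ be generated by $\mathcal P$, $\varphi$, $Q$, $|U|$ and the record. It determines $E$, $Y$ and $M_t$. By Lemma~\ref{lem:info}(a), the law of $(u,\theta)$ given $\mathcal G$ is its law given $(\mathcal P,\varphi,Q,|U|,Y)$. Normal conditioning in \eqref{eq:rep} gives
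\[
\E[\theta\mid\mathcal G,u]=\nu+(1-\beta)\,\tau\kappa|U|\,Qu,
\qquad\nu=\mu+\beta(Y-\mu),\qquad
\beta=\frac{(\kappa'\tau)^2}{\sigma^2}\le\tau^2\Lambda\le\frac1{4J}.
\]
Put $\bar u=\E[u\mid\mathcal G]$ and $\Delta=\E[uu^\top\mid\mathcal G]-I/d$. Then
\begin{equation}
\label{eq:margin}
\E\big[\ip{QM_tu}\theta\mid\mathcal G\big]
=(1-\beta)\,\tau\kappa|U|\,\frac{\tr M_t}d+(1-\beta)\,\tau\kappa|U|\,\tr(M_t\Delta)+\ip{QM_t\bar u}\nu .
\end{equation}
We multiply by $1_E$ and take the expectation of each term.

On $E$, Lemma~\ref{lem:info}(b) and \eqref{eq:trace} bound the first term below by
\[
\frac34\cdot\frac{\kappa}{\sqrt{20dH}}\cdot\frac{\sqrt d}2\cdot\frac12\ge\frac\kappa{24\sqrt H}.
\]
Its contribution is thus at least $\kappa/(30\sqrt H)$.

On $E$, the second term has absolute value at most $\kappa\|\Delta\|_*/\sqrt H$. Bound $1_E$ by the indicator of $|U|\le2\sqrt d$, and apply Lemma~\ref{lem:dilution}(b) conditionally, using \eqref{eq:Z}. The contribution has absolute value at most $3\kappa/\sqrt{mH}$.

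For the third term, $\E|\mu|^2\le\E|\theta|^2=1/(4H)$ and $\E|Y-\mu|^2=d\tau^2+d/\Lambda\le(J+1/4)/H$. Hence $\E|\nu|^2\le1/H$. By Cauchy--Schwarz and Lemma~\ref{lem:dilution}(b), the contribution has absolute value at most $\sqrt{3/(mH)}$.

Replacing $Q$ by $\tilde Q$ costs at most $\E|\theta|/d$, and $\E|\theta|\le1/(2\sqrt H)$. Altogether,
\[
\E\Big[1_E\big(\ip{\tilde QM_tu}\theta-r|\theta|\big)\Big]
\ge\frac1{\sqrt H}\Big(\frac\kappa{30}-\frac6{\sqrt m}-\frac r2\Big).
\]
Since $\kappa=m^{-1/4}$ and $r=O(m^{-1/2}\log m)$, this is at least $\kappa/(50\sqrt H)$ for large $k$. \qed
\end{pf}

The proof does not assume that the learner holds a posterior distribution, or any belief at all. It covers learners that revisit old action sets, and learners that know how the adversary works. The learner may even be told each codeword when its phase ends, since that information is part of $\mathcal P$.

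\section{The Price of Validity}
\label{sect:price}

Theorem~\ref{thm:fc} concerns one round at a time. Section~\ref{subsect:regret} adds up the losses. Section~\ref{subsect:regions} explains why they are due to computation alone.

\subsection{Regret of Efficient Learners}
\label{subsect:regret}

\begin{thm}
\label{thm:regret}
Suppose $\mathrm{NP}\not\subseteq\mathrm{P/poly}$. Fix an efficient learner, a number $\epsilon>0$ and an integer $N\ge3$. For infinitely many $d$, with $T=d^N$, there are a parameter $|\theta|\le1$ and an adversary for which
\[
\E\,\Reg_T\ge d^{9/8-\epsilon}\sqrt T .
\]
The adversary offers only sets from the tractable family $\mathcal A$, with descriptions of length polynomial in $d$.
\end{thm}

\begin{pf}
Choose $\gamma$ so that $1/(8+4/\gamma)>1/8-\epsilon$, and take $k$ and $\mathcal D$ from Theorem~\ref{thm:fc}. The regret of a round is always nonnegative. On the event $E$ for its phase, it is at least $\ip{\tilde QM_tu}\theta-r|\theta|$. Averaging over the normal $\theta$ and using \eqref{eq:H}, we get
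\[
\E\,\Reg_T\ge\frac{\kappa T}{50\sqrt H}\ge\frac\kappa{100\,r}\,d\sqrt T .
\]
We have $\kappa/r=\Omega(m^{1/4}/\log d)$ and $d<4km^2\le4m^{2+1/\gamma}$. So the right side is at least $2d^{9/8-\epsilon}\sqrt T$ for large $k$.

Finally, $\Reg_T\le2T|\theta|$, and $\Pro(|\theta|>1)\le\Pro(\chi^2_d>4d)$ is exponentially small in $d$. By Cauchy--Schwarz, parameters outside the unit ball contribute $o(1)$ to the average. Some fixed parameter in the ball therefore has the stated expected regret. \qed
\end{pf}

Because $N$ is arbitrary, the loss cannot be absorbed into an additive term. No efficient learner has regret $O(d^{9/8-\epsilon}\sqrt T)+\mathrm{poly}(d)$ on $\mathcal A$, and the same holds with any polylogarithmic factor.

\subsection{Confidence Regions}
\label{subsect:regions}

The ellipsoids of Abbasi-Yadkori, P\'al and Szepesv\'ari \cite{oful} contain $\theta$ in all rounds simultaneously, with any prescribed confidence. Believing only those propositions that contain the current ellipsoid is valid in the sense of \cite{bmf,ml}, even when an adversary selects the proposition. The associated learner plays the action with the highest plausible reward. Its expected regret is $O(d\sqrt T\log(dT))$ against every adversary, including ours.

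That learner must maximize a linear function plus an ellipsoidal norm over $A_t$. On $\mathcal A$, this can be done to any polynomial number of bits with an NP oracle. If $\mathrm P=\mathrm{NP}$, the optimal regret is thus attainable efficiently on this family. Theorem~\ref{thm:regret} is close to a converse. Unless NP has small circuits, no efficient procedure can replace that maximization and keep the guarantee.

\section{Conclusions}

Efficient linear optimization over the actions is not enough for optimal learning. Under a standard worst-case assumption, linear bandits with adaptive action sets have a gap between computational and statistical limits that grows as a power of the dimension. This answers the question of Agrawal and Goyal for all polynomial-time learners, with no restriction on how they use the action sets.

The mechanism is the one identified by Balch, Martin and Ferson: the truth lies in a set that the inference neglects. In their setting, a confidence region removes the problem. It does so here as well, but acting on the region is intractable, and every efficient substitute pays in regret.

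\section{Future Work}

We have not determined the best exponent for efficient learners, and we do not claim that $9/8$ is sharp. In our construction, it comes from the decoding radius $r\approx d^{-1/4}$ and the correlation $\kappa\approx\sqrt r$. Codes that can be decoded from a smaller correlation, and that retain the property in Lemma~\ref{lem:dilution}, would be the natural way to raise it.

Our adversary reacts to the learner's actions and rewards, so the theorem says nothing about action sets fixed in advance. Our sets are also optimized by algebraic decoding. It would be useful to know whether a similar gap occurs for sets described by small linear or semidefinite programs.

\begin{thebibliography}{99}

\bibitem{dani} V.~Dani, T.~P. Hayes, S.~M. Kakade, Stochastic linear optimization under bandit feedback, in: Conference on Learning Theory, 2008.

\bibitem{oful} Y.~Abbasi-Yadkori, D.~P\'al, C.~Szepesv\'ari, Improved algorithms for linear stochastic bandits, in: Advances in Neural Information Processing Systems, 2011.

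\bibitem{ag} S.~Agrawal, N.~Goyal, Thompson sampling for contextual bandits with linear payoffs, in: International Conference on Machine Learning, 2013. Section numbers refer to arXiv:1209.3352.

\bibitem{al} M.~Abeille, A.~Lazaric, Linear Thompson sampling revisited, Electronic Journal of Statistics 11 (2017) 5165--5197.

\bibitem{zhu} Y.~Zhu, D.~J. Foster, J.~Langford, P.~Mineiro, Contextual bandits with large action spaces: Made practical, in: International Conference on Machine Learning, 2022.

\bibitem{hb} N.~Hamidi, M.~Bayati, On frequentist regret of linear Thompson sampling, arXiv:2006.06790.

\bibitem{zhc} R.~Zhang, H.~Hadiji, R.~Combes, Linear bandits on ellipsoids: Minimax optimal algorithms, arXiv:2502.17175.

\bibitem{ajp} M.~Abeille, D.~Janz, C.~Pike-Burke, When and why randomised exploration works (in linear bandits), in: Algorithmic Learning Theory, 2025.

\bibitem{kls} T.~Kitamura, S.~Liu, C.~Szepesv\'ari, Randomized exploration for linear bandits via absolute perturbations, arXiv:2606.28616.

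\bibitem{jin} T.~Jin, Nearly minimax-optimal regret for linear contextual bandits with arbitrary adaptive action sets, arXiv:2609.15170.

\bibitem{thompson} W.~R. Thompson, On the likelihood that one unknown probability exceeds another in view of the evidence of two samples, Biometrika 25 (1933) 285--294.

\bibitem{bmf} M.~S. Balch, R.~Martin, S.~Ferson, Satellite conjunction analysis and the false confidence theorem, Proceedings of the Royal Society A 475 (2019) 20180565; arXiv:1706.08565.

\bibitem{ml} R.~Martin, C.~Liu, Inferential Models: Reasoning with Uncertainty, CRC Press, 2016.

\bibitem{bf} I.~B\'ar\'any, Z.~F\"uredi, Computing the volume is difficult, Discrete and Computational Geometry 2 (1987) 319--326.

\bibitem{brieden} A.~Brieden, P.~Gritzmann, R.~Kannan, V.~Klee, L.~Lov\'asz, M.~Simonovits, Deterministic and randomized polynomial-time approximation of radii, Mathematika 48 (2001) 63--105.

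\bibitem{ks} R.~Kumar, D.~Sivakumar, Proofs, codes, and polynomial-time reducibilities, in: IEEE Conference on Computational Complexity, 1999.

\bibitem{wyner} A.~D. Wyner, The wire-tap channel, Bell System Technical Journal 54 (1975) 1355--1387.

\bibitem{dgr} S.~E. Decatur, O.~Goldreich, D.~Ron, Computational sample complexity, SIAM Journal on Computing 29 (2000) 854--879.

\bibitem{bkst} G.~Blanc, C.~Koch, C.~Strassle, L.-Y. Tan, Computational-statistical tradeoffs from NP-hardness, in: IEEE Symposium on Foundations of Computer Science, 2025.

\bibitem{kllm} D.~Kane, S.~Liu, S.~Lovett, G.~Mahajan, Computational-statistical gap in reinforcement learning, in: Conference on Learning Theory, 2022.

\bibitem{gs} V.~Guruswami, M.~Sudan, Improved decoding of Reed--Solomon and algebraic-geometry codes, IEEE Transactions on Information Theory 45 (1999) 1757--1767.

\bibitem{kv} R.~Koetter, A.~Vardy, Algebraic soft-decision decoding of Reed--Solomon codes, IEEE Transactions on Information Theory 49 (2003) 2809--2825.

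\bibitem{dmst} Y.~Deshpande, L.~Mackey, V.~Syrgkanis, M.~Taddy, Accurate inference for adaptive linear models, in: International Conference on Machine Learning, 2018.

\bibitem{ly} R.~J. Lipton, N.~E. Young, Simple strategies for large zero-sum games with applications to complexity theory, in: ACM Symposium on Theory of Computing, 1994.

\end{thebibliography}
\end{document}
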